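\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ther}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\K{\mathcal{K}}
\def\Cb{\bar{C}}
\def\Gb{\bar{G}}
\DeclareMathOperator{\SHI}{SHI}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\rk}{rank}

\begin{document}
\title[The rank of instanton homology]{Mutation and Gauge Theory: the Rank of Instanton Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Suppose that a closed oriented $3$-manifold $Y$ is separated by a surface $\Sigma$ of genus $2$. Regluing the two sides by the hyperelliptic involution $\tau$ produces the mutant $Y^\tau$. Mutants have the same homology, the same Gromov norm~\cite{R87}, and, if they are homology spheres, the same Casson invariant~\cite{Kirk}. The main theorem of Ruberman's paper~\cite{R99} adds the instanton Floer homology $\HF_*$ of homology spheres to this list. It was stated over $\Z$, but there is a gap concerning orientations, and the proof gives the theorem with $\Z/2$ coefficients; see~\cite{Cl} and~\cite[Remark 1.29]{BSc}. The integral statement has remained open. Kronheimer, Mrowka and Ruberman~\cite[Theorem 1.1]{KMR} stated an integral version for admissible bundles, on the basis of the same argument. Baldwin and Sivek~\cite[Conjecture 1.28]{BSc} conjectured that mutation preserves the rank of the framed instanton homology $I^\#$.

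We settle these questions, by showing that the restriction on the coefficients is necessary.

\begin{ther}\label{main}
For every $n$ there is an integral homology sphere $Y$, containing a genus-$2$ surface, such that
$$\rk \HF_*(Y)-\rk \HF_*(Y^\tau)\geq n .$$
The same statement holds with $I^\#$ in place of $\HF_*$.
\end{ther}

So Ruberman's theorem fails over $\Z$ and $\Q$, and hence over $\Z/p$ for all but finitely many primes $p$, even if the grading is ignored. The instanton half of the Baldwin--Sivek conjecture is false. So is the integral statement of~\cite{KMR}, because $I^\#(Y)$ has half the rank of the Floer homology of an admissible bundle on $Y\#T^3$.

For Conway mutation of knots, invariance is known for the rank of knot Floer homology~\cite{Z}, for singular instanton homology mod~$2$~\cite{Sa}, and for reduced Khovanov homology over any field~\cite{KWZ}. The closest negative result is due to Clarkson~\cite{Cl}, who showed that genus-$2$ mutation can change the way in which Heegaard Floer homology is distributed among spin$^c$ structures. Her result does not concern the total rank.

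In Section~\ref{sutured} we find a failure of invariance for sutured manifolds, and in Section~\ref{closed} we transfer it to homology spheres. The transfer is by linear algebra: it shows that some member of a finite list is an example, without saying which one. We make no claim about Conway mutation of knots, the $\Z$-graded groups of Fintushel and Stern, or the Heegaard Floer half of the conjecture.

\begin{notation}
From now on all Floer groups have complex coefficients. Sutures $\gamma$ divide $\partial M$ into regions $R_\pm$, and a bar denotes the same curves with the signs of the regions exchanged. We write $\SHI(M,\gamma)$ for the sutured instanton homology~\cite{KMs} of $(-M,-\gamma)$, and set it equal to $0$ if some component of $M$ has $\chi(R_+)\ne\chi(R_-)$. Maps between these groups, and equations between maps, are understood up to non-zero scalars.
\end{notation}

\section{Mutation and Sutured Floer Homology}\label{sutured}

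The involution $\tau$ fixes the isotopy class of every simple closed curve. It therefore carries a set of sutures $\Gamma$ on $\Sigma$ either to $\Gamma$ or to $\bar\Gamma$, and both cases occur. It preserves the sides of a separating curve, but exchanges the two pairs of pants bounded by three non-separating curves. We will build a mapping cone out of one set of sutures of each kind, so that it has neither symmetry. There are three things to do:
\begin{itemize}
\item[(i)] realize such a cone by a sutured manifold;
\item[(ii)] compute the pairing of two of these cones;
\item[(iii)] show that the other terms which appear are unaffected by mutation.
\end{itemize}

\subsection{Properties of $\SHI$}
We use the following known results.

\smallskip\noindent(A) \emph{Dimensions}~\cite{KMs,GL,Lex}.
The dimension of $\SHI$ is $1$ for a product, and is multiplicative under disjoint union. It is unchanged by passing from $\gamma$ to $\bar\gamma$, by cutting along a product disk, and by cutting along a product annulus whose ends are non-zero in $H_1(R_\pm)$. For irreducible $M$, it is non-zero exactly when $(M,\gamma)$ is taut. Connected sum with a closed manifold $Y$ multiplies it by $\dim I^\#(Y)$, and connected sum with a product sutured manifold doubles it. It is zero if a suture bounds a disk in a boundary component of positive genus.

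\smallskip\noindent(B) \emph{Contact maps}~\cite{BSi,Lgl,BSt}.
Let $M\subset M'$, with every component of $M'-M$ meeting $\partial M'$. A contact structure on $M'-M$, with convex boundary divided by the sutures, induces a map $\SHI(M,\gamma)\to\SHI(M',\gamma')$. These maps are functorial and isotopy invariant. They vanish for overtwisted structures, and are isomorphisms for contact $1$-handles.

A \emph{bypass arc} $a\subset\partial M$ meets $\gamma$ at its two ends and at one interior point~\cite{H}. Orient $a$ and number these points $0,1,2$. The suture through the $i$th point leaves a disk neighborhood $D(a)$ at $l_i$ on the left and at $r_i$ on the right. The sutures in $D(a)$ have three \emph{states}, which do not depend on the orientation of $a$:
$$
-:\{r_0r_1,\,l_0r_2,\,l_1l_2\},\qquad 0:\{l_0r_0,\,l_1r_1,\,l_2r_2\},\qquad +:\{l_0l_1,\,r_0l_2,\,r_1r_2\}.
$$
We fix the meaning of `left' so that attaching bypasses runs through the cycle $-\to0\to+\to-$. The three induced maps form an exact triangle. Maps associated to disjoint arcs commute.

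\smallskip\noindent(C) \emph{Gradings}~\cite{Lkn,GL,W,LY1}.
Let $T\subset M$ be a properly embedded oriented surface without closed components. A boundary curve may miss $\gamma$, provided that it is homologically non-zero in its component of $R_\pm$ and is the only part of $\partial T$ there. Put $m=\frac12|\partial T\cap\gamma|-\chi(T)$. Then $T$ defines a grading with values $-\frac m2,-\frac m2+1,\dots,\frac m2$, whose extreme summands are the groups of the decompositions along $\pm T$. Disjoint surfaces define compatible gradings, which add under union. Bypass maps preserve the grading if $\partial T$ misses $D(a)$. A finger move of $\partial T$ across $\gamma$ shifts the grading by $\pm\frac12$. This sign is determined by the sign of the region containing the new bigon and the side of $\partial T$ on which it lies, and it changes when either of these does.

In the references $m$ is even and every boundary curve meets $\gamma$. One reduces to that case by finger moves of the sign which does not alter the decomposition. If the decomposition has an unbalanced component, the extreme summand is zero, in agreement with our convention. For in a closure it is a common top eigenspace for two homologous surfaces of different Euler characteristics.

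\smallskip\noindent(D) \emph{Euler characteristic}~\cite{LY2}.
The Euler characteristic of $\SHI$, graded by $H_1(M)/\mathrm{torsion}$, is the sutured torsion of~\cite{FJR}, up to a unit.

\subsection{Folds and handles}
The first lemma is a form of the familiar fact that adding a parallel pair of sutures doubles the dimension. Suppose that $\gamma=\gamma_0\cup\partial A$, where $A$ is an annular component of $R_\pm$. Let $a$ and $b$ be disjoint bypass arcs which begin on $\partial A$, cross $A$ in opposite directions, and end on $\gamma_0$. Putting one of them in state $\pm$ gives $\gamma_0$ with a long finger running around $A$. So the arcs define maps
$$\iota_a,\iota_b:\SHI(M,\gamma_0)\to\SHI(M,\gamma),\qquad \pi_a,\pi_b:\SHI(M,\gamma)\to\SHI(M,\gamma_0).$$

\begin{lemma}\label{fold}
The composition $\pi_b\iota_a$ is an isomorphism. In particular $\iota_a$ is injective, and $\dim\SHI(M,\gamma)=2\dim\SHI(M,\gamma_0)$. If $\partial T$ misses both arcs and crosses $A$ once, then the degrees of $\iota_a$ and $\iota_b$ differ by $\pm1$.
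\end{lemma}
\begin{proof}
List the states of $a$ and $b$ in that order. The map $\pi_b\iota_a$ is also the composition $(-,0)\to(-,+)\to(0,+)$. The third terms of the triangles containing these two maps are $(-,-)$ and $(+,+)$. Each has a contractible suture in $A$, so both maps are isomorphisms. The dimension formula follows from the triangle for $a$.

In the states $(-,0)$ and $(0,-)$, the tip of the finger forms a bigon with $\partial T$. The two bigons lie in regions of the same sign, but on opposite sides of $\partial T$. The last assertion now follows from (C).
\end{proof}

Now let $\eta$ and $\beta$ be any two disjoint bypass arcs. Orient them so that the region behind the start of $\eta$ has the same sign as the region beyond the end of $\beta$. Attach a $1$-handle to $M$ along $D(\eta)\cup D(\beta)$, and run six parallel sutures over it, joining $l_i(\eta)$ to $l_{2-i}(\beta)$ and $r_i(\eta)$ to $r_{2-i}(\beta)$. The cocore grades the resulting group by $-1,0,1$. We refer to the part of degree $0$ as the \emph{middle summand}. By (C), each of the \emph{outer summands} is the group of $M$ itself, with the sutures changed inside the two disks.

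\begin{lemma}\label{handle}
The middle summand is the third term of an exact triangle containing the composition of bypass maps
$$f:\SHI(M,\gamma(-,0))\to\SHI(M,\gamma(0,0))\to\SHI(M,\gamma(0,+)),$$
where the entries are the states of $\eta$ and $\beta$. The triangle commutes with bypass maps away from the two disks, and preserves the gradings of surfaces which miss them.
\end{lemma}
The statement is suggested by the contact category of a disk~\cite{HT}.
\begin{proof}
Number the six strands cyclically so that the states $-$ and $0$ of $\eta$ are the matchings $x=\{12,36,45\}$ and $y=\{23,14,56\}$. At $\beta$, the matching $y$ is state $0$ and $x$ is state $+$. Take a bypass arc on the handle, crossing strands $1,2,3$. Its state $+$, which we call $U$, caps off $12$ at the $\eta$ end and $23$ at the $\beta$ end. Its state $-$, called $U'$, does the reverse. We will identify the degree $0$ part of the map $\SHI(U)\to\SHI(U')$.

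For each of $U$ and $U'$, undoing a finger move gives a cocore which meets the sutures four times, and the two finger moves have opposite signs. So each group has two summands, one of degree $0$ and one an outer summand. Decomposing along these cocores, we find that the degree $0$ summands belong to the fillings $(x,y)=\gamma(-,0)$ and $(y,x)=\gamma(0,+)$ respectively.

When four strands run over the handle, an arc across three of them has states $\pm$ with only two strands. These are the two decompositions, with a contact $1$-handle attached. They occupy different degrees, so the triangle splits. Moving the arc over by one strand exchanges their roles. Hence both the inclusion of the degree $0$ part of $\SHI(U)$ and the projection to that of $\SHI(U')$ are bypass maps.

The map to be identified is thus induced by a contact $1$-handle followed by three bypasses. The same manifold and sutures are obtained by attaching the two bypasses defining $f$, and then a contact $1$-handle. These two contact structures agree outside a ball, namely the handle together with collars of the two disks. The second is tight on this ball. If the first is also tight, then they are isotopic~\cite{E}, and we are done by (B).

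The structure on the ball does not depend on $M$, so it is enough to find one $M$ for which the first map is non-zero. Take two balls, with the matching $\{34,25,16\}$ outside each disk. Then $(x,y)$ and $(y,x)$ are products. Attaching the handle gives a ball with three sutures, whose group is zero. So in this case the map is an isomorphism between one-dimensional spaces.
\end{proof}

\subsection{The basic configuration}

\begin{construction}\label{config}
Write $\Sigma=T_1\cup_cT_2$, a union of punctured tori, with $T_1$ on the left of $c$. Let $\delta_i,t_i\subset T_i$ be simple closed curves meeting once. Let $A$ be an annular neighborhood of $\delta_2$, with boundary $\delta'\cup\delta''$. Take the sutures $c\cup\delta'\cup\delta''$, with $R_+=T_1\cup A$. Mark points
$$x_0,\ y_1,\ x_1,\ z,\ x_2,\ y_2$$
in this cyclic order on $c$, and choose three disjoint bypass arcs as follows.
\begin{itemize}
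\item The arc $\alpha$ runs from $x_0$ to $x_1$ in $T_2-A$, and then to $x_2$ in $T_1-\delta_1$. Its first half together with $[x_0,x_1]$ is parallel to $\delta''$ in $T_2-A$. Its second half together with $[x_1,x_2]$ is parallel to $\delta_1$.
\item The arc $\beta$ runs from $\delta''$ to $y_1$ in $T_2-A$, and then to $y_2$ parallel to the second half of $\alpha$.
\item The arc $\eta$ runs from $\delta''$ across $A$ to $\delta'$, and then to $z$ in $T_2-A$.
\end{itemize}
Call this configuration $\K$, and let $\Gamma(i,j,k)$ denote the sutures with $\eta,\alpha,\beta$ in states $i,j,k$.
\end{construction}

Let $C,G,C'$ be obtained from the single curve $c$ by putting $\alpha$ in states $0,+,-$. These are isotopic to $\Gamma(\pm,j,0)$ for $j=0,+,-$, and $\Gamma(0,j,0)$ is obtained from them by adding $\partial A$. Put $G'=\Gamma(0,0,-)$, and let $Q$ be the four-holed sphere obtained by cutting $\Sigma$ along $\delta_1\cup\delta_2$. From the definition of the states we read off:
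\begin{itemize}
\item $G$ consists of copies of $\delta_1$ and $\delta_2$, and the curve $d=\alpha\cup[x_2,x_0]$, which lies in $Q$ and meets $c$ twice.
\item $G'$ has the same description, with $d$ replaced by a band sum of $\delta_1$ and $\delta''$ along an arc crossing $c$ once.
\item $C'$ is a single curve in $Q$ which separates $\delta_1$ from $\delta_2$. It meets $d$ twice, once along $[x_2,x_0]$ and once in $D(\alpha)$. So $C'$ is the image of $C$ under a power of the Dehn twist along $d$.
\end{itemize}

We need the following bypass maps. The arc $\alpha$ gives $p:C\to G$ and $\tilde p:\Gamma(0,0,0)\to\Gamma(0,+,0)$. Changing $\eta$ from $-$ to $0$ gives maps which we call $\iota$. The arc $\beta$ gives
$$g:\Gamma(0,0,0)\to\Gamma(0,0,+),\qquad u:\Gamma(0,+,0)\to\Gamma(0,+,+).$$
The third terms of the triangles containing $p$ and $g$ are $C'$ and $G'$.

In $\Gamma(0,+,0)$ there are three parallel curves $\delta',\delta'',\delta'''$, the last passing through $y_1$. The arc $\beta$ crosses $\delta''$ and $\delta'''$ and ends on $d$, so $\Gamma(0,+,+)$ is isotopic to $G$. Also, $\Gamma(0,-,+)$ has a contractible suture between the second halves of $\alpha$ and $\beta$. Hence $\Gamma(0,0,+)\to\Gamma(0,+,+)$ induces an isomorphism, which we treat as an identification. (This is an instance of bypass rotation~\cite{HKM}.) Commuting the bypasses, we obtain
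\begin{equation}\label{factor}
g=u\tilde p,\qquad f:=g\iota=\xi p:C\to G,\qquad\text{where }\ \xi=u\iota:G\to G.
\end{equation}

Besides $\K$ we will use $\bar\K$, $\tau\K$ and $\tau\bar\K$. In these, the roles of $(C,G)$ are played by $(\Cb,\Gb)$, $(C,\Gb)$ and $(\Cb,G)$ respectively, and likewise for $(C',G')$. Nothing below depends on which of the four is called $\K$.

\subsection{Sutures on $\Sigma\times I$}
Let $H(\Gamma_0,\Gamma_1)$ be the group of $\Sigma\times[0,1]$ with
$$R_+=R_-(\Gamma_0)\times0\ \cup\ R_+(\Gamma_1)\times1 .$$
A bypass layer may be attached on the top or on the bottom. This makes $H$ covariant in $\Gamma_1$ and contravariant in $\Gamma_0$, and we write $p_*$, $p^*$, and so on. Maps on the top commute with maps on the bottom.

The annuli $t_1\times I$ and $t_2\times I$ define a bigrading, and `degree' will refer to its second component. By (C), all our maps are homogeneous, and the degree of a map at one end does not depend on what is placed at the other end.

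\begin{lemma}\label{dims}
\begin{enumerate}
\item $H(\Gamma,\bar\Gamma)=H(\bar\Gamma,\Gamma)=0$ for $\Gamma=C,C',G,G'$.
\item $H(G,G)$ has dimension $8$, and $H(C,C)$ has dimension $2$ and lies in a single bidegree.
\item For the pairs $(C,G)$, $(C',G)$ and $(C,G')$, in either order and with any signs, $H$ has dimension $4$. Its bidegrees are the corners of a unit square.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), $R_+$ has Euler characteristic $-2$ and is homologous to the annuli $\Gamma\times I$, so the manifold is not taut.

In the other cases $\delta_1\times I$ and $\delta_2\times I$ can be placed so as to be product annuli. Cutting along them gives $Q\times I$, with a new suture on each of the four vertical annuli. For $(C,C)$, two product disks reduce this to a solid torus with four sutures parallel to $c$. The dimension is $2$ and the torsion is $1-[c]=0$, so by (D) the two generators have the same bidegree. For $(G,G)$ the picture is the same with two more parallel pairs, so the dimension is $8$.

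In (3), the curves on the top and bottom of $Q\times I$ meet twice. So $Q\times I$ is the exterior of a planar tetrahedral graph, and the sutures are meridians. Two opposite edges carry two sutures each, and the others carry one. Remove the two pairs and contract those edges. The result is the exterior of a planar graph with two vertices joined by four edges, which is a product. By Lemma~\ref{fold} the dimension is $4$. The same steps show that the torsion is $(1-[\delta_1])(1-[\delta_2])$, and (D) gives the bidegrees.
\end{proof}

Each group in (3) thus has a \emph{lower half} and an \emph{upper half}, two-dimensional and in adjacent degrees. A homogeneous map between such a group and $H(C,C)$ has rank at most $1$.

\begin{lemma}\label{degree}
The maps $\xi_*$ and $\xi^*$ have degree $\pm1$. Hence they have rank at most $2$ on the groups in Lemma~\ref{dims}(3) which involve $G$.
\end{lemma}
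\begin{proof}
In $\Gamma(0,+,0)$, let $a$ be an arc crossing $\delta',\delta'',\delta'''$. Apply Lemma~\ref{fold} to the annulus between $\delta''$ and $\delta'''$, with the arcs $\beta$ and $a$ reversed. It shows that $u\iota_a$ induces an automorphism, which must have degree $0$. Applied to $A$ and the arcs $a$ and $\eta$, the lemma shows that the degrees of $\iota_a$ and $\iota$ differ by $\pm1$. The same contractible sutures and bigons appear when the layers are attached on the bottom.
\end{proof}

Put one of the four configurations on the bottom of $\Sigma\times I$, and attach the handle of Lemma~\ref{handle} along its arcs $\eta$ and $\beta$. We mark the sutures of this configuration with a subscript $0$. Let $F(\Gamma)$ be the middle summand when the top has sutures $\Gamma$. Lemma~\ref{handle}, with the roles of the arcs exchanged since we look from below, gives an exact triangle
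\begin{equation}\label{cone}
H(G_0,\Gamma)\xrightarrow{f^*}H(C_0,\Gamma)\longrightarrow F(\Gamma)\longrightarrow H(G_0,\Gamma)
\end{equation}
which is natural in $\Gamma$. As $F$ is a natural direct summand, bypass triangles and Lemma~\ref{fold} apply to it.

Now put $\K$ on the top, and attach its handle as well. Let $h$ be the dimension of the summand which is in the middle for both handles. It is a function of the bottom configuration, and by Lemma~\ref{handle},
\begin{equation}\label{h}
h=\dim F(C)+\dim F(G)-2\rk\bigl(f_*:F(C)\to F(G)\bigr).
\end{equation}

\begin{lemma}\label{opposite}
We have $h(\bar\K)=h(\tau\K)=4$. Moreover:
\begin{enumerate}
\item for $\Gamma=C,\Cb,C',\Cb'$, the maps $\xi_*$ on $H(\Gamma,G)$ and $\xi^*$ on $H(G,\Gamma)$ carry one half isomorphically to the other;
\item $f^*:H(G,C)\to H(C,C)$ and $f_*:H(C,C)\to H(C,G)$ have rank $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
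Here $G_0=\Gb$ and $G_0'=\Gb'$, while $C_0$ is $C$ or $\Cb$. By~\eqref{cone} and Lemma~\ref{dims}, $F(G)\cong H(C_0,G)$ has dimension $4$, and $k=\dim F(C)$ is at least $4$.

Since $f^*=\iota^*g^*$, the dimension of its cone is at most the sum of the dimensions of the cones of $\iota^*$ and $g^*$. Thus
$$\dim F(G')\le\dim H(C_0,G')+\dim H(\Gb',G')=4 .$$
The triangle for $p_*$ shows that $\dim H(C_0,C')\ge4$. On $H(\Gb,C')$, the map $f^*=p^*\xi^*$ has rank at most $2$. So~\eqref{cone} gives $\dim F(C')\ge4$.

Now consider the maps induced on $F$. The source of $g_*$ has dimension $2k$. The triangles for $g$ and $p$, with the two estimates above, give
$$\rk g_*\ge k,\qquad \rk p_*\le k/2 .$$
Each term in the triangle for $\tilde p$ has twice the dimension of the corresponding term for $p$, so $\rk\tilde p_*=2\rk p_*\le k$. But $g=u\tilde p$. It follows that $\rk p_*=k/2$, and that $u_*$ is injective on the image of $\tilde p_*$. As $\iota_*$ is injective,
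$$\rk f_*=\rk(\tilde p\iota)_*=\rk(\iota p)_*=k/2\ge2 .$$
On the other hand $f=\xi p$, so this rank is at most $2$ by Lemma~\ref{degree}. Therefore $k=4$, $h=4$, and $\xi_*$ has rank $2$ on $H(C_0,G)$.

The arcs and sutures used to define $\xi$ all miss a parallel copy of $d$, on the side away from $\beta$. Twisting along it shows that $\xi_*$ also has rank $2$ on $H(C',G)$ and $H(\Cb',G)$. For $\tau\K$, the equation $k=4$ says that $H(\Gb,C)\to H(C,C)$ has rank $1$. Applying $\tau$ gives the first half of (2).

The remaining assertions follow from the same argument with top and bottom exchanged. One takes duals of all the groups, to keep $F$ covariant.
\end{proof}

\begin{lemma}\label{halves}
The kernel of $f_*:H(G,C)\to H(G,G)$ is the upper half if $\deg\xi_*=1$, and the lower half if $\deg\xi_*=-1$. The image of $f^*:H(G,G)\to H(C,G)$ is the upper half if $\deg\xi^*=1$, and the lower half if $\deg\xi^*=-1$.
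\end{lemma}
\begin{proof}
The configuration $\tau\bar\K$ provides a bypass triangle $\Cb\to G\xrightarrow{q}\Cb'\to\Cb$. By Lemma~\ref{dims}, the map $q^*:H(\Cb',\Gamma)\to H(G,\Gamma)$ is an isomorphism for $\Gamma=C$ and is injective for $\Gamma=G$. Also $p_*:H(\Cb',C)\to H(\Cb',G)$ is an isomorphism, since $H(\Cb',C')=0$. These maps identify the kernel of $f_*$ with that of $\xi_*$ on $H(\Cb',G)$, which is given by Lemma~\ref{opposite}.

Similarly, $q_*:H(\Gamma,G)\to H(\Gamma,\Cb')$ is an isomorphism for $\Gamma=C$ and is onto for $\Gamma=G$, and $p^*:H(G,\Cb')\to H(C,\Cb')$ is an isomorphism. These identify the image of $f^*$ with that of $\xi^*$ on $H(G,\Cb')$.
\end{proof}

\begin{lemma}\label{same}
We have $h(\tau\bar\K)\le8$ and $h(\K)\ge10$.
\end{lemma}
\begin{proof}
In both cases $G_0=G$. Lemma~\ref{halves}, applied to the bottom configuration, gives $\dim F(G)=8+4-4=8$.

For $\tau\bar\K$ we have $C_0=\Cb$, so $F(C)\to H(G,C)$ is an isomorphism. By naturality, the rank in~\eqref{h} is at least that of $f_*:H(G,C)\to H(G,G)$, which is $2$. Thus $h\le8$.

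For $\K$, Lemma~\ref{opposite}(2) gives $\dim F(C)=4$, and we must show that the rank in~\eqref{h} is at most $1$. Normalize the gradings so that $H(C,C)$, $p_*$ and $p^*$ have degree $0$, and orient $t_2$ so that $\deg\xi^*=1$. Since $f^*=p^*\xi^*$ is non-zero on $H(G,C)$, this group lies in degrees $-1$ and $0$. The kernel of $f_*$ on it is one of the halves, and is invariant under $\xi^*$. By Lemma~\ref{opposite}(1) it must be the upper half, so $\deg\xi_*=1$. Since $f_*=\xi_*p_*$ is non-zero on $H(C,C)$, the group $H(C,G)$ lies in degrees $0$ and $1$.

Grade $F$ so that~\eqref{cone} reads
$$H(G,\Gamma)_{j-1}\xrightarrow{f^*}H(C,\Gamma)_j\longrightarrow F(\Gamma)_j\longrightarrow H(G,\Gamma)_{j-1}.$$
Then $F(C)=F(C)_0\oplus F(C)_1$, and both summands are two-dimensional.

The map $f_*$ takes $F(C)_1$ to $F(G)_2$. The latter injects into $H(G,G)$, because $H(C,G)_2=0$. Since $f_*$ kills $H(G,C)_0$, it kills $F(C)_1$.

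Finally, $F(C)_0$ contains the image of $H(C,C)$, which is a line. Now $f_*H(C,C)$ lies in $H(C,G)_1$, which is the image of $f^*$ and so maps to zero in $F(G)$. Hence $f_*$ kills this line too.
\end{proof}

\subsection{The sutured example}
Let $W$ be $\Sigma\times I$ with the configuration $\K$ and its handle at each end, and let $\gamma_0,\gamma_1$ be the sutures on the two boundary components. Its mutant $W^\tau$ along $\Sigma\times\frac12$ has $\tau\K$ on the bottom. Define $s(W)$ to be the sum of the dimensions of $\SHI(W)$ for the four sets of sutures
$$\gamma_0\cup\gamma_1,\qquad\bar\gamma_0\cup\gamma_1,\qquad\gamma_0\cup\bar\gamma_1,\qquad\bar\gamma_0\cup\bar\gamma_1,$$
and define $s(W^\tau)$ in the same way.

\begin{theorem}\label{W}
$s(W)>s(W^\tau)$.
\end{theorem}
\begin{proof}
Split each group using the two cocores. In an outer summand for one of the handles, that handle is replaced by a set of sutures $\Gamma$ on $\Sigma$, and the sum includes both $\Gamma$ and $\bar\Gamma$. The mutation can be moved to that end of $\Sigma\times I$, where it preserves the pair $\{\Gamma,\bar\Gamma\}$ up to isotopy. (If $\Gamma$ has a contractible component, the terms vanish.) So these summands contribute equally to $s(W)$ and $s(W^\tau)$. The remaining ones contribute at least $2(10+4)$ to $s(W)$, and at most $2(8+4)$ to $s(W^\tau)$, by Lemmas~\ref{opposite} and~\ref{same}.
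\end{proof}

We will also need to know the shape of the sutures.

\begin{lemma}\label{shape}
Each $\gamma_i$ consists of two curves, which divide a surface of genus $3$ into two twice-punctured tori.
\end{lemma}
\begin{proof}
Write $l_i,r_i$ for the points on $\partial D(\eta)$, and $l_i',r_i'$ for those on $\partial D(\beta)$. Outside the disks, the sutures are the arcs $l_0l_0'$, $r_0r_0'$, $l_1r_1$, $r_1'l_2$, $r_2r_2'$ and $l_2'l_1'$. With the strands on the handle, these form the two cycles
$$r_0\,r_0'\,r_2\,r_2'\qquad\text{and}\qquad l_0\,l_0'\,l_2\,r_1'\,r_1\,l_1\,l_1'\,l_2' .$$
The first runs over the handle twice in the same direction, so it does not separate. Hence $R_+$ and $R_-$ are connected. Their Euler characteristics are equal, and therefore are $-2$.
\end{proof}

\section{Mutation of homology spheres}\label{closed}

The usual closure of $W$ joins its two boundary components, and $\Sigma$ then ceases to separate. We have to close up the two sides independently. This leaves no way of comparing the signs of $\gamma_0$ and $\gamma_1$, which is why the sum $s(W)$ is the relevant quantity.

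\subsection{Passing to a link exterior}
The exterior of a framed link will be given two sutures on each boundary torus, parallel to the framing.

\begin{theorem}\label{link}
There is a framed link in $S^3$, disjoint from a genus-$2$ Heegaard surface $\Sigma$, whose exterior $E$ satisfies $\dim\SHI(E)\ne\dim\SHI(E^\tau)$.
\end{theorem}
\begin{proof}
For a sutured manifold with $\sigma$ sutures, put $\nu=2^{-\sigma/2}\dim\SHI$. By Lemma~\ref{fold}, $\nu$ is unchanged by adding a parallel pair, as long as the regions on both sides of the pair meet other sutures.

Suppose that a link exterior $E$ is cut into pieces $Z$ by $m$ disjoint pairs of pants, whose boundary curves are parallel to the sutures. Add sutures until there are some between any two of these curves. By (C), each pair of pants defines a grading with the two values $\pm\frac12$. Decomposing along it creates three sutures. Hence
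\begin{equation}\label{statesum}
\nu(E)=2^{3m/2}\sum\ \prod_Z\nu(Z),
\end{equation}
where the sum is over the $2^m$ ways of orienting the pairs of pants.

Embed $W$ in $S^3$ with $\Sigma$ as a Heegaard surface, and let $N_0,N_1$ be the components of the complement. By~\cite{My}, $N_i$ contains a knot $K_i$ whose exterior $N_i'$ is irreducible and has no essential disks or annuli. Give $K_i$ any framing, and put the sutures $\gamma_i$ on $\partial N_i$. Then $N_i'$ is taut. Indeed $R_+$ has Thurston norm $2$. A surface in its class has an even number of boundary curves, so a surface of smaller norm would consist of annuli and tori. One of the annuli would be essential, since the two curves of $\gamma_i$ are not parallel. So $\nu(N_i')>0$, and this number is the same for $\gamma_i$ and $\bar\gamma_i$.

On each $\partial N_i$, use Lemma~\ref{shape} to extend $\gamma_i$ to a pants decomposition, by adding two non-separating curves in each twice-punctured torus. Call the two curves in $R_+$ $e_1$ and $e$. Cutting $R_+$ along $e_1$ gives a four-holed sphere $P$. Let $e'\subset P$ be a curve with geometric intersection number $2$ with $e$. In a collar $P\times[0,2n_i]\subset N_i'$, place a copy of $e$ at each even level and a copy of $e'$ at each odd level.

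Our link consists of the pants curves and these additional copies, all with their surface framings, together with $K_0$ and $K_1$. Choose its tubular neighborhood to contain $\partial P\times[0,2n_i]$, and call the exterior $E(n_0,n_1)$. The pairs of pants in $\partial W$ and in the integer levels cut it into $W$, $N_0'$, $N_1'$, and $2n_0+2n_1$ layers.

Each layer is the exterior of a planar tetrahedral graph. It is balanced when two of its four pairs of pants are positive. The six such choices are equivalent under symmetry, and have the same value $\nu=\theta$, which is positive by the proof of Lemma~\ref{dims}(3). Record the coorientations of the two pairs of pants at a given level as $++$, $--$, $+-$ or $-+$. Passing through $2n$ layers then contributes the matrix
$$
\theta^{2n}\begin{pmatrix}1&0&0&0\\0&1&0&0\\0&0&1&1\\0&0&1&1\end{pmatrix}^{2n}
$$
to~\eqref{statesum}. It follows that for $n_0,n_1\ge1$,
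$$\nu(E(n_0,n_1))=\kappa^{n_0+n_1}\bigl(a+4^{n_0}b_0+4^{n_1}b_1+4^{n_0+n_1}b_2\bigr),$$
with $\kappa$ a universal positive constant, and coefficients independent of the $n_i$.

The number $a$ collects the terms in which the two pairs of pants in $R_+$ have the same sign, on both components of $\partial W$. For $N_i'$ to be balanced, those in $R_-$ must then have the other sign. So the sutures are $\gamma_i$ or $\bar\gamma_i$, up to parallel pairs. Thus $a$ is a universal positive multiple of $\nu(N_0')\,\nu(N_1')\,s(W)$.

The same formula holds for the mutants, with $s(W^\tau)$ in place of $s(W)$. Since $a$ is determined by the four values with $n_0,n_1\in\{1,2\}$, Theorem~\ref{W} shows that one of these values changes under mutation.
\end{proof}

\subsection{Splicing with the figure-eight knot}
Let $L$ be a framed link with $r\ge1$ components in a homology sphere, and let $E$ be its exterior. For $J\subset\{1,\dots,r\}$, form $Y_J$ by replacing the neighborhood of each $L_j$, $j\in J$, by the exterior of the figure-eight knot. The meridian of the figure-eight is glued to the framing curve of $L_j$, and its longitude to the meridian of $L_j$. Each $Y_J$ is a homology sphere.

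\begin{theorem}\label{splice}
$$\sum_J(-1)^{r-|J|}\dim\HF_*(Y_J)=2\dim\SHI(E)=\sum_J(-1)^{r-|J|}\dim I^\#(Y_J).$$
\end{theorem}
\begin{proof}
Let $K,K',K''$ be the Borromean rings. Let $X_s$ be the exterior of $K$ after $s$-surgery on $K'$ and $(-1)$-surgery on $K''$. Then $X_\infty$ is a solid torus and $X_1$ is the figure-eight exterior. If both surgery coefficients were $0$ we would get $T\times S^1$, where $T$ is a punctured torus and the circle is the meridian of $K$. The manifold $X_0$ is obtained from $T\times S^1$ by cutting along a non-separating vertical torus and regluing by a Dehn twist. This torus is a capped-off Seifert surface of $K'$, and we give $X_0$ the bundle with $w_2$ dual to the meridian of $K'$.

Attach one of $X_\infty,X_0,X_1$ to each boundary torus of $E$. The result is either a homology sphere or carries an admissible bundle. Vary one of the choices, keeping the others fixed. Floer's exact triangle~\cite{BD,Sc} reads
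$$\HF_*(Y_\infty)\to\HF_*(Y_0)\to\HF_*(Y_1)\to\HF_*(Y_\infty),$$
and its first map is induced by the trace of the surgery on $K'$.

We claim that this map is zero. Precede the trace by the $2$-handle cobordism for $K''$. Before any surgery, $K'$ and $K''$ each bound a disk disjoint from $K$. The added cobordism is therefore a product blown up once, and induces an isomorphism. In the composite, the disk bounded by $K'$ and the core of its handle form a sphere of square $0$, on which $w_2$ is non-zero. The boundary $S^1\times S^2$ of its neighborhood carries no flat connection, so stretching the neck shows that the composite induces zero. This proves the claim, and so
$$\dim\HF_*(Y_0)=\dim\HF_*(Y_1)-\dim\HF_*(Y_\infty).$$

Using this $r$ times, we find that the first sum in the theorem is $\dim\HF_*(\hat Y)$, where $\hat Y$ has a copy of $X_0$ on every boundary torus. Excision along the vertical tori~\cite[Theorem 7.7]{KMs} does not change this dimension. It removes the Dehn twists, and merges the $r$ copies of $T\times S^1$ into $T^{(r)}\times S^1$, where $T^{(r)}$ is a torus with $r$ holes. This is the closure of a link exterior used in~\cite[\S2]{KMa}, following Floer. The group $\SHI(E)$ is one of the two generalized eigenspaces of the point class, which have equal dimensions. This proves the first equation.

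For the second, repeat the argument after taking connected sums with $T^3$ and its admissible bundle. The manifold $\hat Y\#T^3$ is the analogous closure for the split union of $L$ and an unknot with meridional sutures. By (A), its Floer homology has dimension $4\dim\SHI(E)$. Passing to $I^\#$ divides all dimensions by $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the link of Theorem~\ref{link}, and let $r$ be the number of its components. Since $\tau$ extends over a handlebody, $E^\tau$ is also the exterior of a framed link in $S^3$. Take the connected sum with $k$ copies of the Brieskorn sphere $\Sigma(2,3,7)$, away from the link and the surface. This sphere has $\dim I^\#=3$~\cite{Sc}, so by (A) the dimensions of $\SHI$ for the two exteriors now differ by at least $3^k$.

The homology spheres constructed from $E^\tau$ are the mutants $Y_J^\tau$ of those constructed from $E$. By Theorem~\ref{splice}, there is a $J$ for which
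$$\bigl|\dim\HF_*(Y_J)-\dim\HF_*(Y_J^\tau)\bigr|\ge2^{1-r}3^k,$$
and there is a $J$ for which the same holds for $I^\#$. Now take $k$ large, and exchange the two mutants if necessary.
\end{proof}

\begin{remark}
The gradings in (C) come from eigenspace decompositions which are not available in characteristic $2$, so there is no conflict with the mod~$2$ theorem of~\cite{R99}. In fact, that theorem and the universal coefficient theorem show that for the pair in the first part of Theorem~\ref{main}, the $2$-primary torsion of $\HF_*(Y^\tau;\Z)$ has at least $n$ more cyclic summands than that of $\HF_*(Y;\Z)$.
\end{remark}

\end{document}
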